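\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\ii}{\mathrm i}\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\mathtt e}\newcommand{\ft}{\mathfrak t}
\newcommand{\sn}{\mathsf n}\newcommand{\sm}{\mathsf m}
\newcommand{\sk}{\mathsf c}\newcommand{\sh}{\mathsf h}
\newcommand{\nb}[1]{[\![#1]\!]}

\title{Unbounded Sobolev orbits for the cubic NLS\\ on all irrational rectangular tori}
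\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on two-dimensional rectangular tori whose periods have irrational ratio. For every such torus and every $s>1$ we construct solutions which start arbitrarily small in $H^s$ and whose $H^s$ norm tends to infinity. No Diophantine condition is imposed.

On irrational tori only finite growth was known, and growth from small data in $H^s$ only for a null set of ratios. Unbounded orbits were recently found by Chen on the square torus. We show that the failure of exact resonance on an irrational torus can be compensated by harmonics of a small one-dimensional solution.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem for dispersive equations on compact manifolds is whether a solution can send part of its energy to higher and higher frequencies. For the defocusing cubic nonlinear Schr\"odinger (NLS) equation on a two-dimensional torus the conservation laws control the $H^1$ norm, so such a cascade is detected by the norms of higher order. Bourgain \cite{Bou} raised the following question.

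\begin{question}\label{q}
Is there a solution with $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$ for some $s>1$?
\end{question}

On the square torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions whose $H^s$ norm passes from an arbitrarily small to an arbitrarily large value. Guardia and Kaloshin \cite{GK} estimated the time that this takes, and finite growth near one-dimensional quasi-periodic solutions was obtained in \cite{GHHMP}. Unbounded orbits were constructed for the resonant system \cite{Hani} and on $\R\times\T^2$ \cite{HPTV}. Very recently Chen answered Question \ref{q} on the square torus.

\begin{theorem}[Chen \cite{Chen}]\label{thm:chen}
For every $s>1$ there are arbitrarily small data in $H^s(\T^2)$ whose solutions satisfy $\|u(t)\|_{H^s}\to\infty$ as $t\to+\infty$.
\end{theorem}

These constructions rest on the many exact resonances of the square lattice. Consider instead the torus $\T^2_\omega=\R/2\pi\Z\times\R/2\pi\omega^{-1}\Z$. If $\omega^2$ is irrational, the only resonant quartets are rectangles with sides parallel to the axes, and Staffilani and Wilson \cite{SW} observed that these do not support the mechanism of \cite{CKSTT}. Other results also point to greater stability on irrational tori \cite{DG,HPSW,BC}. In the opposite direction, Giuliani and Guardia proved the following by means of quasi-resonances (see \cite{Giu} for convolution potentials).

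\begin{theorem}[Giuliani--Guardia \cite{GG}]\label{thm:GG}
Let $s>0$, $s\ne1$. For almost every $\omega$ there are solutions on $\T^2_\omega$ whose $H^s$ norm grows by any given factor. For $\omega$ in a set of Hausdorff dimension $(1+s)^{-1}$ there are solutions whose $H^s$ norm passes from an arbitrarily small to an arbitrarily large value.
\end{theorem}

The restriction in the second statement reflects a real obstacle. For typical $\omega$, a nonresonant quartet of frequencies of size $K$ misses resonance by at least about $K^{-2}$. Modes which are small in $H^s$ interact at the rate $K^{-2s}$, which is much smaller when $s>1$.

In this paper we remove all conditions on $\omega$ for $s>1$, and replace finite growth by growth to infinity. Together with Theorem \ref{thm:chen}, this answers Question \ref{q} on every rectangular torus.

\section{Main results}

We consider
\begin{equation}\label{NLS}
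\ii u_t=-\Delta u+|u|^2u,\qquad (x,y)\in\T^2_\omega ,
\end{equation}
which is the complex conjugate of the equation in \cite{GG}. We write $u=\sum_{n=(j,k)\in\Z^2}u_ne^{\ii(jx+\omega ky)}$ and
\[
\|u\|_s^2=\sum_n\langle n\rangle^{2s}|u_n|^2,\qquad
\langle n,n'\rangle_\omega=jj'+\omega^2kk',\qquad \lambda(n)=\langle n,n\rangle_\omega .
\]

\begin{theorem}\label{thm:main}
Let $\omega>0$ be any irrational number, $s>1$ and $\mu>0$. Then \eqref{NLS} has a global solution $u\in C([0,\infty);H^s)$ with
\[
\|u(0)\|_s\le\mu,\qquad \lim_{t\to+\infty}\|u(t)\|_s=\infty .
\]
\end{theorem}

\begin{corollary}\label{cor}
The same conclusion holds on every rectangular torus of dimension at least two. On each of these tori, for all $s>1$ and $0<\mu<\mathcal C$, there are a smooth solution and a time $T$ with $\|u(0)\|_s\le\mu$ and $\|u(T)\|_s\ge\mathcal C$.
\end{corollary}

We add some remarks.
\begin{itemize}
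\item Badly approximable ratios, such as $\sqrt2$ or the golden mean, are included. Neither statement of Theorem \ref{thm:GG} covers them.
\item The ranges of $s$ and of the dimension are optimal for Question \ref{q}. The $H^1$ norm is always bounded, and on the circle the equation is integrable.
\item As in Theorem \ref{thm:chen}, the unbounded orbit is only known to lie in $H^s$. We do not obtain unbounded orbits with $C^\infty$ data, and we give no rate of growth. General non-rectangular tori and the range $0<s<1$ of Theorem \ref{thm:GG} are not treated.
\end{itemize}

\subsection{Known results on the one-dimensional equation}

Integrals are taken with respect to the normalized measure, and $M=\int|u|^2$. Multiplying $u$ by $e^{2\ii Mt}$ replaces $|u|^2$ by $|u|^2-2M$ in \eqref{NLS}. We work with this equation from now on. Let $\ell^{r,a}$ be the space $\ell^r$ with weight $\langle j\rangle^a$, and identify functions with their Fourier coefficients.

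On the circle there are Birkhoff coordinates $U=\Psi(\xi)$, $\xi=(\xi_j)_{j\in\Z}$, with actions $I_j=|\xi_j|^2$ \cite{GKbook}. The map $\Psi$ is symplectic and tangent to the identity at $0$. We use the following properties near the origin.
\begin{itemize}
\item[(B1)] As a function of independent variables $(\xi,\bar\xi)$, $\Psi$ is bounded and analytic from a ball of $\ell^1$ to $\ell^1$, and $\Psi-\mathrm{Id}$ is bounded and analytic from a ball of $\ell^{1,1}$ to $\ell^{1,2}$. For each $a\ge1$, on a small ball of $\ell^2$, the maps $\Psi^{\pm1}$ are analytic in $\ell^{2,a}$ and at most double its norm.
\item[(B2)] Mass and momentum equal $\sum I_j$ and $\sum jI_j$, so $\Psi$ commutes with phase rotations and translations. The Hamiltonian is a function $h(I)$, and the equation reads $\ii\dot\xi_j=\Omega_j(I)\xi_j$.
\item[(B3)] $\Omega_j=j^2+\chi_j(I)$, where $I\mapsto\chi(I)$ is analytic from a ball of $\ell^2$ to $\ell^2$, $\chi(0)=0$ and $d\chi(0)=-\mathrm{Id}$.
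\end{itemize}
For (B1) and (B2) see \cite[Theorems 1.1 and 1.2]{Mas}. Property (B3) is \cite[Theorem 18.1 and Corollary 18.2]{Mol}, in the form given in \cite[\S2.1 and Appendix A]{Chen}.

We call a finitely supported $I\ge0$ \emph{small} if $\sum\langle j\rangle\sqrt{I_j}<\rho_0$. Here $\rho_0$ is fixed so that we are well inside all these balls and $\|d\chi+\mathrm{Id}\|\le1/100$.

A \emph{harmonic} is a finitely supported integer sequence $\ell$. Its \emph{charge} is $\sum\ell_j$, and we put $\pi(\ell)=\sum j\ell_j$, $E(\ell)=\sum j^2\ell_j$ and $|\ell|=\sum|\ell_j|$. The unit sequences are denoted $e_j$. For $\xi_j=\sqrt{I_j}e^{\ii\theta_j}$,
\[
\Psi(\xi)=\sum_{\ell\text{ of charge }1}U_\ell(I)\,e^{\ii\ell\cdot\theta}e^{\ii\pi(\ell)x},\qquad
U_\ell=c_\ell(I)\prod_jI_j^{|\ell_j|/2},
\]
where $c_\ell$ is analytic for complex $I$ with $\sum|I_j|^{1/2}<2\rho_0$. The equation becomes the identity
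\begin{equation}\label{conj}
\sum_j\Omega_j(\xi_j\partial_{\xi_j}-\bar\xi_j\partial_{\bar\xi_j})\Psi+\partial_x^2\Psi=(|\Psi|^2-2M)\Psi .
\end{equation}

On $\T^2_\omega$ write $u=U+v$, where $U$ is the mean in $y$. We use the coordinates $w=(w_n)_{n\in\Z^2}$ given by $w_{(j,0)}=\xi_j$ on the \emph{axis} $k=0$ and by $w_n=u_n$ off the axis. The Hamiltonian is
\begin{equation}\label{Ham}
H=h(I)+\sum_{k\ne0}\lambda(n)|w_n|^2+\int\Big(2\big(|U|^2-{\textstyle\int}|U|^2\big)|v|^2+\mathrm{Re}(\bar U^2v^2)+2\mathrm{Re}(\bar Uv)|v|^2+\tfrac12|v|^4\Big)-\Big(\int|v|^2\Big)^2 .
\end{equation}

\subsection{The inductive step}

Fix $\omega$ and $s$, and put
\[
s_0=\frac{1+s}2,\qquad \delta=\frac{s-1}{200s^2},\qquad r=\lceil(s+2)/\delta\rceil .
\]
Fix a prime $\varpi\equiv1\pmod4$ and integers $\iota,c_*$ prime to $\varpi$ with $\iota^2\equiv-1\pmod\varpi$. If $\omega^2\in\Q$, we choose them so that $\omega^2\equiv c_*^2\pmod{\varpi^2}$. For $q$ prime to $\varpi$ let
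\[
\Gamma_q=\{(j,k)\in\Z^2:\ q\mid k,\quad j\equiv\iota c_*k\ (\mathrm{mod}\ \varpi)\}.
\]
This lattice meets the axis in $\varpi\Z$. The flow preserves the property of being supported in $\Gamma_q$.

\begin{definition}
A \emph{state} is a triple $(I,q,\eta)$, where $I$ is small and supported in $\varpi\Z$, $q\geq1$ is prime to $\varpi$, and $\eta>0$ is small. A solution $w\in C([0,T];H^s)$ is \emph{confined} by this state if it is supported in $\Gamma_q$ and
\[
\big\||w(t)|-\sqrt I\big\|_{s_0}\le\eta,\qquad \big\||w(t)|-\sqrt I\big\|_s\le\eta e^{\eta t},\qquad 0\le t\le T .
\]
Here moduli are taken componentwise, and $I$ is extended by zero off the axis.
\end{definition}

\begin{proposition}\label{prop:step}
Let $(I^0,q_0,\eta)$ be a state and $G\ge1$. There are a state $(I',q,\eta')$, a site $h_*>0$ with $h_*^s(\sqrt{I'_{h_*}}-\eta')\ge G/2$, and constants $C,c,T_0>0$ with the following property. For every $T\ge T_0$ and every $w'$ confined by $(I',q,\eta')$ on $[0,T]$, there is a solution $w$ confined by $(I^0,q_0,\eta)$ on $[0,T]$ such that
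\[
\|w(t)-w'(t)\|_{s_0}\le Ce^{-ct},\qquad 0\le t\le T.
\]
\end{proposition}

\subsection{Heuristics}

The general scheme follows Chen \cite{Chen}, to whom we owe these ideas:
\begin{itemize}
\item A harmonic of a one-dimensional solution turns a right triangle of frequencies into a three-wave interaction, and each triangle can have its own harmonic.
\item The cascade ends on the axis, where it joins the next one-dimensional background. Auxiliary modes on the axis absorb what is left.
\item The orbit is selected by terminal conditions.
\end{itemize}
The anisotropic dilation of the frequencies comes from \cite{GG}. Birkhoff coordinates on the axis were used in this way in \cite{MP,GHHMP}.

After dilation by $(p,q)$, a right triangle misses resonance by a multiple of $\de=p^2-\omega^2q^2$. This number can be kept bounded, but in general not small. We cancel it with a harmonic whose time frequency is exactly the missing amount. To show that such harmonics have nonzero coefficients, we continue the actions analytically to zero, where all contributions have the same sign.

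We give these harmonics the size $q^{-2\delta}$, so that their mutual resonances are negligible. The price is that the background can now drive unwanted interactions which are faster than the chosen ones. Most are excluded by a small change of the actions. One is an exact resonance for every $\omega$: a mode $(j,k)$ can decay into a mode near $(0,k)$ and one near $(j,0)$. It is ruled out by the congruence defining $\Gamma_q$. The few remaining coincidences are excluded by arithmetic.

\paragraph{Plan of the paper.} Section \ref{sec:L} constructs the set of frequencies, and Section \ref{sec:bg} the background. Section \ref{sec:model} studies the finite-dimensional model. Section \ref{sec:nf} contains the normal form, and Section \ref{sec:app} the approximation argument. In Section \ref{sec:end} we prove Proposition \ref{prop:step} and the main results.

In Sections \ref{sec:L}--\ref{sec:app} the data of Proposition \ref{prop:step} are fixed. The integer $q$ tends to infinity after the other choices have been made, and $\eta'$ is chosen last. Implicit constants do not depend on $q,\eta',T,w'$. A constant $C_q$ may depend on $q$.

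\section{Construction of the set $\Lambda$}\label{sec:L}

\begin{lemma}\label{lem:pq}
There is a sequence of pairs $(p,q)$ of positive integers with $q\to\infty$, $q_0\mid q$, $\varpi\nmid q$ and $p\equiv c_*q\pmod{\varpi^2}$, along which $\de=p^2-\omega^2q^2$ has a limit $\de_\infty$. If $\omega^2\notin\Q$, then $\de_\infty\notin\Q$. If $\omega^2\in\Q$, then $\de=\de_\infty<0$. In both cases there are integers $t\to\infty$, prime to $\varpi$, with $\mathrm{dist}(t^2\de_\infty,\varpi^2\Z)\to0$.
\end{lemma}
\begin{proof}
The conditions $q_0\mid q$ and $p\equiv c_*q$ define a lattice. Continued fractions give bases $(v_n,v_{n+1})$ of it, with $|v_n|\lesssim|v_{n+1}|\to\infty$, such that $|p-\omega q|\lesssim|v_{n+1}|^{-1}$ on both vectors. The binary forms $(X,Y)\mapsto\de(Xv_n+Yv_{n+1})$ therefore have bounded coefficients. Their discriminant is $4\omega^2q_0^2\varpi^4$. Along a subsequence they converge to an indefinite form with this discriminant, and $v_n,v_{n+1}$ are constant modulo $\varpi$.

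The condition $\varpi\nmid q$ removes a proper sublattice of pairs $(X,Y)$. If $\omega^2\notin\Q$, the limit form cannot be rational on all remaining pairs, because its discriminant is irrational. We fix a pair where it is irrational. If $\omega^2\in\Q$, we fix a pair where it is negative; then $\de$ has bounded denominator and is eventually constant. In both cases $p-\omega q\to0$, so $|q|\to\infty$, and we may take $p,q>0$.

In the first case the last assertion is Weyl's equidistribution theorem for $t\equiv1\pmod\varpi$. In the second, the numerator of $\de$ is divisible by $\varpi^2$, and we take for $t$ multiples of its denominator.
\end{proof}

Identify $\R^2$ with $\C$. For rational parameters $r_0,\dots,r_{N-1}$ set $\sn_N=\varpi$ and
\[
\sn_i=\frac{\sn_{i+1}}{1+\ii r_i},\quad \sm_i=\ii r_i\sn_i\quad(0\le i<N),\qquad
\sh_i=\frac{|\sm_i|^2}{\mathrm{Re}\,\sm_i},\quad \sk_i=\sh_i-\sm_i\quad(0\le i\le N-2).
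\]
Let $\tilde\Lambda$ be the set of these points. The real points $\sn_N$ and $\sh_i$ are called \emph{roots}. The \emph{triangles} are the triples $(\sn_i,\sm_i;\sn_{i+1})$ and $(\sm_i,\sk_i;\sh_i)$. Each triangle $\ft=(x,y;z)$ has orthogonal \emph{legs} $x,y$ and \emph{hypotenuse} $z=x+y$. We put
\[
a_\ft=x_1y_1=-x_2y_2 .
\]

\begin{lemma}\label{lem:chain}
For every $\kappa_0>0$ we can choose $N$ and the $r_i$ so that, after multiplication by an integer, $\tilde\Lambda\subset\Z^2$ and the following hold.
\begin{itemize}
\item[(P1)] Every point satisfies $x_1\ne0$ and $x_1\equiv\iota x_2\pmod\varpi$. If it is not a root, $x_1$ and $x_2$ are prime to $\varpi$.
\item[(P2)] The points are distinct. Two orthogonal points are the legs of a triangle. If $x\ne z$ are points with $x\perp z-x$, they are a leg and the hypotenuse of a triangle.
\item[(P3)] $\sum_\ft c_\ft a_\ft\ne0$ for every integer vector $c$ with $0<|c|\le r$.
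\item[(P4)] If a root $\sh$ is not the hypotenuse of $\ft$, then $a_\ft$ and $\sh^2-4a_\ft$ are not both squares. If $\omega^2\in\Q$, then $\de_\infty(\sh^2-4a_\ft)$ is not a rational square, for any root and any triangle.
\item[(P5)] $|\sn_0|^{2s}+\sum_i|\sm_i|^{2s}<\kappa_0|\sn_N|^{2s}$.
\end{itemize}
\end{lemma}
\begin{proof}
We use Hilbert's irreducibility theorem in the following form \cite[Theorem 3.5.3]{Serre}. Given finitely many nonzero rational functions and finitely many rational functions which are not squares, the rational points where the former are nonzero and the latter take non-square values are dense in $\R^N\times\Q_\varpi^N$. A function which is negative at some real point is not a square.

\emph{(P5).} If all $r_i$ equal $\bar r$, the left side is at most $\big((1+\bar r^2)^{-Ns}+\bar r^{2s-2}\big)|\sn_N|^{2s}$, since $\sum|\sm_i|^2\le|\sn_N|^2$. Take $\bar r$ small and then $N$ large. This gives a nonempty open real condition.

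\emph{(P1).} Lift $\iota$ to a square root of $-1$ in $\Z_\varpi$ and put $x^\pm=x_1\pm\iota x_2$. Require that $1+\iota r_{N-1}$ have valuation one and that $r_i\equiv1$ for $i<N-1$. Then $x^+$ is a unit and $x^-\equiv0$ for $x=\sn_i,\sm_i$ with $i<N$. Hence $\sh_i\equiv0$, and $\sk_i$ behaves like $\sm_i$. This is an open $\varpi$-adic condition, and the common denominator is prime to $\varpi$.

\emph{(P2).} We check that no other relation holds identically. The arguments $\varphi_i$ of the $\sn_i$, $i<N$, are independent variables, and $\varphi_N=0$. The points $\sn_i,\sk_i$ have direction $\varphi_i$, and $\sm_i$ has direction $\varphi_i+\pi/2$. This settles orthogonality. Next,
\[
|\sn_i|=|\sn_{i+1}||\cos(\varphi_i-\varphi_{i+1})|,\quad |\sm_i|=|\sn_{i+1}||\sin(\varphi_i-\varphi_{i+1})|,\quad
|\sh_i|=\frac{|\sm_i|}{|\sin\varphi_i|},\quad |\sk_i|=|\sh_i||\cos\varphi_i| .
\]
The trigonometric factors here have distinct zero sets. If $x\perp z-x$ identically, then $|x|/|z|$ is the modulus of the cosine of the angle between $x$ and $z$. It is thus at most one such factor, with no denominator. By the formulas, for two differently labelled points this happens only for a leg and its hypotenuse.

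\emph{(P3).} The numbers $k_i=\mathrm{Im}\,\sn_i$, $i<N$, are independent variables. The $a_\ft$ are $k_i(k_i-k_{i+1})$ for $i<N$ and $(k_i-k_{i+1})^2$ for $i\le N-2$, with $k_N=0$. Looking successively at $k_0,k_1,\dots$ shows that they are linearly independent.

\emph{(P4).} If the hypotenuse of $\ft$ is not a root, $a_\ft$ changes sign. Otherwise $a_\ft=(\mathrm{Im}\,\sm_j)^2$ for some $j$. For its own root, $\sh^2-4a_\ft$ is a nonzero square. For another root it is positive at generic points with $r_j=0$. It is also negative somewhere. If $\sh=\sh_i$, take $r_i=0$. If $\sh=\sn_N$, take $\sn_{j+1}=\sn_{N-1}$; then $\mathrm{Im}\,\sm_j$ can be as large as $\frac12\sh\cos\varphi_{N-1}(1+\sin\varphi_{N-1})$, which exceeds $\sh/2$ for small $\varphi_{N-1}>0$. In particular $\sh^2-4a_\ft$ is always positive somewhere, and $\de_\infty<0$ when $\omega^2\in\Q$.
\end{proof}

In Section \ref{sec:bg} we fix one of the integers $t$ of Lemma \ref{lem:pq} and replace $(p,q,\de,\de_\infty)$ by $(tp,tq,t^2\de,t^2\de_\infty)$. The rest of this section holds for any such $t$. Define
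\[
L(x_1,x_2)=(px_1,qx_2),\qquad \Lambda=L\tilde\Lambda\subset\Gamma_q .
\]
We keep the words root and triangle for the images. We have
\begin{equation}\label{bil}
\langle Lx,Ly\rangle_\omega=\omega^2q^2\,x\cdot y+\de\,x_1y_1 .
\end{equation}
In particular, a triangle $\ft=(k,l;n)$ of $\Lambda$ satisfies $\lambda(k)+\lambda(l)-\lambda(n)=-2\de a_\ft$.

\begin{lemma}\label{lem:class}
Let $q$ be large. Let $k,l,n\in\Gamma_q$, at least two of them off the axis, satisfy $k+l=n+(S,0)$ with $|S|\le(\log q)^3$. Assume that $n\notin\{k,l\}$ and that $D=\lambda(k)+\lambda(l)-\lambda(n)$ satisfies $|D|<q^{0.9}$.
\begin{itemize}
\item[(a)] If two of $k,l,n$ belong to $\Lambda$, then $S=0$ and $(k,l;n)$ is a triangle, up to the order of the legs.
\item[(b)] If $n\in\Lambda$, then $k,l$ are off the axis and $|k_1|,|l_1|\gtrsim q$. The number of such triples with $|D|\le(\log q)^3$ is $q^{o(1)}$.
\end{itemize}
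\end{lemma}
\begin{proof}
Write $S$ also for $(S,0)$. Then $D=S^2-2\langle k-S,l-S\rangle_\omega$.

(a) Suppose $k,l\in\Lambda$. By \eqref{bil} and (P2) they are the legs of a triangle, since otherwise $|D|\gtrsim q^2$. Then $D=2S(k_1+l_1)+O(1+S^2)$ and $|k_1+l_1|\ge p$, which forces $S=0$. If $k,n\in\Lambda$, argue in the same way with $l-S=n-k$.

(b) Suppose that $l$ is on the axis. Then $n$ is off the axis, and $\langle k-S,l-S\rangle_\omega=(n_1-l_1)(n_1-k_1)$. The first factor is nonzero because $\varpi\mid l_1$ and $\varpi\nmid n_1$. The second is nonzero because $k\ne n$. Their sum is $n_1-S$, so their product is $\gtrsim q$ in modulus, a contradiction.

Hence $|k_2l_2|\ge q^2$, and so $|(k_1-S)(l_1-S)|\gtrsim q^2$. Since $|k|,|l|\lesssim q$, the lower bound follows. Finally, $k_2$ takes boundedly many values. For given $n,S,k_2$, the quantity $D$ is a quadratic polynomial in $k_1$ with leading coefficient $2$. This gives the count.
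\end{proof}

\begin{lemma}\label{lem:acc}
There is $c>0$ such that the following holds for large $q$. If $k,l\in\Gamma_q$ are off the axis, $k+l$ is a root and $|\langle k,l\rangle_\omega-\de a_\ft|\le c$, then $k,l$ are the legs of $\ft$.
\end{lemma}
\begin{proof}
Otherwise there is a subsequence of counterexamples with $\langle k,l\rangle_\omega-\de a_\ft\to0$, for a fixed triangle $\ft$ and a fixed root $L\sh$. Write $k=(j,qm)$ and $l=(p\sh-j,-qm)$. The integer $m$ is bounded, so we may assume it is constant. We have $\langle k,l\rangle_\omega=Z+\de m^2$ with $Z=j(p\sh-j)-p^2m^2\in\Z$. Thus eventually
\[
Z=\de_\infty(a_\ft-m^2),\qquad Y^2=\Delta p^2-4Z,\qquad\text{where } Y=2j-p\sh,\quad \Delta=\sh^2-4m^2 .
\]
If $Z=0$, then $a_\ft=m^2$ and $\sh^2-4a_\ft$ are squares. By (P4), $\sh$ is the hypotenuse of $\ft$. So $k$ is a leg of $\ft$ or the mirror image of a leg in the axis. By (P1) the mirror images are not in $\Gamma_q$.

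If $Z\ne0$, then $\de_\infty$ is rational, so $\omega^2\in\Q$ and $\de=\de_\infty$. If $\Delta=0$, then $Y^2=\de(\sh^2-4a_\ft)$, against (P4). Otherwise
\[
(\omega^2qY)^2=\omega^2(p^2-\de)(\Delta p^2-4Z).
\]
This quartic in $p$ has distinct roots, because $4Z=\Delta\de$ would mean $\sh^2=4a_\ft$, again against (P4). By Siegel's theorem \cite[Theorem IX.4.3]{Sil} it takes square values at only finitely many integers $p$, a contradiction.
\end{proof}

\section{The one-dimensional background}\label{sec:bg}

\begin{lemma}\label{lem:high}
Let $F$ be finite and let $\xi$ be supported in $F$ and lie well inside the complex ball of $\ell^{1,1}$. Then, uniformly as $|m|\to\infty$,
\[
\partial_{\xi_m}\Psi=e^{\ii mx}+O(|m|^{-1}),\qquad \partial_{\bar\xi_m}\Psi=O(|m|^{-1}),\qquad \chi_m=O(|m|^{-1}).
\]
The first two errors are measured in the sum of the moduli of the coefficients of all harmonics, with a weight $e^{\rho|\ell|}$, $\rho>0$.
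\end{lemma}
\begin{proof}
By (B1) and Cauchy's estimate, both errors are $O(|m|)$ in $\ell^{1,2}$, also for $\theta$ in a complex strip. By (B2), the harmonic $\ell$ sits at the frequency $\pm m+\pi(\ell)$. Its coefficient is therefore $\lesssim e^{-2\rho|\ell|}|m|\langle\pm m+\pi(\ell)\rangle^{-2}$, which gives the first two claims. For the third, differentiate \eqref{conj} in $\xi_m$ and take the harmonic $\ell=0$. The function $2|\Psi|^2-2M$ has mean zero in $x$, so the right side is $O(|m|^{-1})$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $U_\ell\ne0$ on a compact set $\mathcal K$ of small actions supported in a finite set $F$, and let $f\ne0$. For large $|m|$, the function $c_{\ell+e_m-e_{m+f}}$ does not vanish on $\mathcal K$.
\end{lemma}
\begin{proof}
Let $W=\partial_{\xi_m}\partial_{\bar\xi_{m+f}}\Psi$, evaluated at $\xi$ supported in $F$, and let $W_{\ell'}$ be its harmonics. Apply $\partial_{\xi_m}\partial_{\bar\xi_{m+f}}$ to \eqref{conj}. The harmonic $\ell'$ of the left side is $(-2fm+O(1))W_{\ell'}$, and the right side is bounded. So each $W_{\ell'}$ tends to $0$. By uniform analyticity in $\theta$, $W\to0$. The same holds with $m$ and $m+f$ exchanged. By Lemma \ref{lem:high}, the right side then equals $2\Psi e^{-\ii fx}+o(1)$. Hence $(-2fm+O(1))W_\ell=2U_\ell+o(1)$, and $W_\ell\ne0$.
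\end{proof}

\begin{lemma}\label{lem:sign}
Let $j_0<j_1,j_2$ be distinct and $k_1,k_2\ge0$. Then $c_\ell(0)\ne0$ for $\ell=e_{j_0}\pm\sum_{i=1}^2k_i(e_{j_i}-e_{j_0})$.
\end{lemma}
\begin{proof}
We show by induction that $c_\ell(0)$ is real, with the sign of $(-1)^{(|\ell|-1)/2}$. For $|\ell|=1$ it equals $1$. For $|\ell|\ge3$, the terms of lowest degree in \eqref{conj} give
\[
\big(E(\ell)-\pi(\ell)^2\big)c_\ell(0)=\sum c_{\ell_1}(0)\overline{c_{\ell_2}(0)}c_{\ell_3}(0).
\]
The sum runs over harmonics of charge one with $\ell=\ell_1-\ell_2+\ell_3$ and $|\ell|=|\ell_1|+|\ell_2|+|\ell_3|$. It is not empty, and all the $\ell_i$ belong to the family in the statement. With $d_i=j_i-j_0>0$,
\[
E(\ell)-\pi(\ell)^2=\pm\sum k_id_i^2-\Big(\sum k_id_i\Big)^2<0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:bg}
There are an integer $t$ as in Lemma \ref{lem:pq}, small actions $I^*$ with finite support $F\subset\varpi\Z$, distinct sites $j_\ft,j_\ft+\varpi\in\varpi\Z\setminus F$, and harmonics $\ell_\ft$ with the following properties.
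\begin{itemize}
\item[(i)] $\|\sqrt{I^*}-\sqrt{I^0}\|_s\le\eta/4$.
\item[(ii)] $\ell_\ft-e_{j_\ft}+e_{j_\ft+\varpi}$ is supported in $F$, $\ell_\ft$ has charge $1$, and $\pi(\ell_\ft)=0$.
\item[(iii)] $\ell_\ft\cdot\Omega(I^*)=-2a_\ft t^2\de_\infty$ and $c_{\ell_\ft}(I^*)\ne0$.
\item[(iv)] The map $I_F\mapsto(\ell_\ft\cdot\Omega)_\ft$ is a submersion at $I^*$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: harmonics with $\ell\cdot\chi=0$.} The set $\{\chi(\tau I^0):0\le\tau\le1\}$ is compact in $\ell^2$. We take all new sites in $\varpi\Z$ so far out that its tails there are at most a small number $\epsilon_0$.

For each triangle choose successively three negative sites of increasing modulus and one positive site, and give each a tiny positive action. Since $\chi\in\ell^2$ and $d\chi$ is close to $-\mathrm{Id}$, we can arrange that the values of $\chi$ at these four sites are nonzero, with strictly decreasing moduli. Call the resulting actions $I^1$. Two of the first three values have the same sign. So among the four sites there are $j_0<j_1,j_2$ such that $\chi_{j_0}$ lies strictly between $\chi_{j_1}$ and $\chi_{j_2}$. Hence there are arbitrarily large $k_1,k_2$ for which
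\[
\ell^1_\ft=e_{j_0}+\sum_{i=1}^2k_i(e_{j_i}-e_{j_0})
\]
has $\ell^1_\ft\cdot\chi(I^1)$ bounded.

The vectors $v_\ft=\ell^1_\ft/\|\ell^1_\ft\|_{\ell^2}$ are orthonormal. By (B3) and the contraction principle, the equations
\[
v_\ft\cdot\chi(I(\tau))=0\quad\text{for all }\ft,\qquad I(\tau)=\tau I^1+\sum_\ft u_\ft(\tau)v_\ft ,
\]
have a unique small solution $u(\tau)$, which is real analytic on $[0,1]$. It satisfies $u(0)=0$ and $|u(\tau)|\lesssim\epsilon_0+\|I^1-I^0\|_{\ell^2}$, and $u(1)\to0$ as the $k_i$ grow. The number of new sites is fixed in advance. So for small $\epsilon_0$ the whole path lies in the domain of the functions $c_\ell$, even if some actions become negative.

By Lemma \ref{lem:sign}, the analytic functions $c_{\ell^1_\ft}(I(\tau))$ are nonzero at $\tau=0$. Choose $\tau$ close to $1$ where they are all nonzero. We obtain nonnegative actions, as close to $I^0$ as we wish, with $\ell^1_\ft\cdot\chi=0$ and $U_{\ell^1_\ft}\ne0$.

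We shall add to each $\ell^1_\ft$ at most four signed unit vectors at new sites. For any such $\ell_\ft$, the differential of
\[
u\mapsto\Big(\ell_\ft\cdot\chi\big(I+{\textstyle\sum}u_{\ft'}v_{\ft'}\big)\big/\|\ell^1_\ft\|_{\ell^2}\Big)_\ft
\]
is within $1/10$ of $-\mathrm{Id}$. This will give (iv). It also lets us correct small errors in the numbers $\ell_\ft\cdot\chi$ by small changes of the actions, uniformly in the new sites.

\emph{Step 2: the momentum.} Put $f=\pi(\ell_\ft^1)-\varpi$, which is nonzero for large $k_i$. Let $\ell^2_\ft=\ell^1_\ft+e_m-e_{m+f}$, with $m=m_\ft\in\varpi\Z$ large. Then $\pi(\ell^2_\ft)=\varpi$. We have $c_{\ell^2_\ft}\ne0$ by Lemma \ref{lem:pair}, and $\chi_m,\chi_{m+f}\to0$. Give the new sites tiny positive actions and correct as above. Then $\ell^2_\ft\cdot\chi=0$ and $U_{\ell^2_\ft}\ne0$. Let $F$ be the support of these actions.

\emph{Step 3: the time frequency.} Let $E_t\in\varpi^2\Z$ be nearest to $t^2\de_\infty$. Put $\ell_\ft=\ell^2_\ft+e_{j_\ft}-e_{j_\ft+\varpi}$, where $j_\ft$ is defined by
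\[
E(\ell_\ft)=E(\ell^2_\ft)-2\varpi j_\ft-\varpi^2=-2a_\ft E_t .
\]
Since $E(\ell^2_\ft)/\varpi^2\equiv\pi(\ell^2_\ft)/\varpi=1\pmod2$, we have $j_\ft\in\varpi\Z$. By (P3) the $a_\ft$ are distinct and nonzero. So as $t\to\infty$ the $j_\ft$ tend to infinity and move apart. It remains to achieve $\ell_\ft\cdot\chi=-2a_\ft(t^2\de_\infty-E_t)$. Both sides tend to zero, so a correction tending to zero does this. By Lemma \ref{lem:pair}, $c_{\ell_\ft}\ne0$ at the corrected point when $t$ is large.
\end{proof}

From now on the factor $t$ is absorbed into $(p,q)$, and $t$ again denotes time.

\section{The quasi-resonant model}\label{sec:model}

Given couplings $\gamma_\ft>0$, consider the system $\beta'=\mathcal F(\beta)$ on $\C^\Lambda$ to which each triangle $\ft=(k,l;n)$ contributes the terms
\begin{equation}\label{toy}
\gamma_\ft\beta_k\beta_l\ \text{ in }\beta_n',\qquad -\gamma_\ft\beta_n\bar\beta_l\ \text{ in }\beta_k',\qquad -\gamma_\ft\beta_n\bar\beta_k\ \text{ in }\beta_l' .
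\end{equation}
Every $\beta^*$ supported on the roots is an equilibrium. If $\beta^*$ is real, then $D\mathcal F(\beta^*)$ is symmetric as a real linear map. Its eigenvalues are $0$ and the numbers $\pm\gamma_\ft\beta^*_n$, for the triangles $\ft$ whose hypotenuse $n$ is a root.

\begin{lemma}\label{lem:toy}
For every $A>0$ there are couplings, an equilibrium $\beta^*$ which is positive on the roots with $\beta^*_{\sn_N}=1$, and a solution $\beta^0$ with the following properties.
\begin{itemize}
\item The nonzero eigenvalues of $D\mathcal F(\beta^*)$ have modulus at least $1$, and $|\beta^0(\tau)-\beta^*|\le Ce^{-\tau}$ for $\tau\ge0$.
\item $|\beta^0_n(0)|<2$ for $n\in\{\sn_0,\sm_0,\dots,\sm_{N-1}\}$, and $|\beta^0_n(0)|<A$ for all other $n$.
\end{itemize}
\end{lemma}
\begin{proof}
We work with real solutions and add the triangles by descending induction on $i$. The top triangle, with coupling $1$, has the solution $\beta_{\sn_N}=\tanh\tau$, $\beta_{\sn_{N-1}}=\beta_{\sm_{N-1}}=\mathrm{sech}\,\tau$.

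Suppose that a solution $Y(\tau)$ has been found for the triangles of index greater than $i$, and that $x=\beta_{\sn_{i+1}}$ has initial value $x_0$ close to $1$. Add the variables $(n,m,c,h)$ at $(\sn_i,\sm_i,\sk_i,\sh_i)$, and give both new triangles a large coupling $\gamma$. In the time $\gamma\tau$, the limit $\gamma^{-1}=0$ is
\[
x'=nm,\quad n'=-xm,\quad m'=-xn-hc,\quad c'=-hm,\quad h'=mc,
\]
with the other variables frozen. Fix a small $A_0<A$. Near $n=m=c=0$, $h=A_0$, the equilibria form a normally hyperbolic manifold with normal eigenvalues $\pm\sqrt{x^2+h^2}$.

On the stable curve of the equilibrium with $x=x_0$, $h=A_0$ we have
\[
x^2+n^2=x_0^2,\qquad c^2+h^2=A_0^2,\qquad m^2=n^2+c^2 .
\]
On the branch with $n,m>0$ write $(x,n)=x_0(\cos\phi,\sin\phi)$. Then $-\phi'=m\ge x_0\sin\phi$. So this branch contains a point with $x=0$, $n=x_0$, $m\le x_0+A_0$ and $|c|,|h|\le A_0$.

For every $\gamma$, the curve $(Y(\tau),0,0,0,A_0)$ is a bounded solution. By Fenichel's theorem \cite{Fen}, the strong stable fibre of its initial point depends continuously on $\gamma^{-1}\ge0$, on compact pieces. For large $\gamma$ the fibre therefore contains a point arbitrarily close to the one just found. The orbit of this point approaches $(Y(\tau),0,0,0,A_0)$ at an exponential rate at least $\gamma A_0/2\ge1$. This is the next solution.
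\end{proof}

Put $h_*=p\,\sn_N$ and $\eps=Gh_*^{-s}$, so that $\eps$ is comparable to $q^{-s}$. We fix $\kappa_0$ in (P5), and then $A$, so small that for all large $q$
\begin{equation}\label{cost}
\|\eps\beta^0(0)\|_s\le\eta/20 .
\end{equation}
This is possible because $|Lx|/h_*\le C(\omega)|x|/\sn_N$.

\section{Birkhoff normal form}\label{sec:nf}

\subsection{Choice of the actions}

Let $g=q^{-2\delta}$, let $\mathcal S$ be the set of the sites $j_\ft,j_\ft+\varpi$, and let $\mathbb F=F\cup\mathcal S$. In this section and the next, $I$ and $\theta$ are indexed by $\mathbb F$. By Proposition \ref{prop:bg}, we can give the two sites of each triangle actions equal to a suitable constant times $g$, and change $I^*_F$ by $o(1)$, so that
\begin{equation}\label{tune}
\ell_\ft\cdot\Omega(I)=-2\de a_\ft,\qquad 2|U_{\ell_\ft}(I)|=(\gamma_\ft+o(1))g .
\end{equation}
Let $\mathcal L$ be the lattice generated by the $\ell_\ft$.

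\begin{lemma}\label{lem:excl}
There is $I^\flat$ satisfying \eqref{tune} such that
\[
|D+\ell\cdot\Omega(I)|\gtrsim q^{-4\delta}\qquad\text{for }|I-I^\flat|\le q^{-5\delta},\quad \ell\notin\mathcal L,\quad |\ell|\le(\log q)^2,
\]
whenever $D=0$ or $D$ is as in Lemma \ref{lem:class}(b).
\end{lemma}
\begin{proof}
We may assume $|D|\le(\log q)^3$. This leaves $q^{o(1)}$ pairs $(D,\ell)$. By (B3), the frequencies $\Omega_j$, $j\in\mathbb F$, are bi-Lipschitz coordinates for $I$. Let those with $j\notin\{j_\ft\}_\ft$ vary in a cube of side $q^{-3\delta}$, and determine the $\Omega_{j_\ft}$ from the first equation in \eqref{tune}. The actions change by $O(q^{-3\delta})=o(g)$, so the second equation persists.

Write $\ell=\sum c_\ft\ell_\ft+\ell'$, where $\ell'\ne0$ vanishes at the $j_\ft$. On the cube, $\ell\cdot\Omega$ is a constant plus $\ell'\cdot\Omega$. So $|D+\ell\cdot\Omega|<q^{-4\delta}$ holds on a fraction $O(q^{-\delta})$ of the cube. We choose a point outside all these sets. Moving $I$ by $q^{-5\delta}$ changes $\ell\cdot\Omega$ by $o(q^{-4\delta})$.
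\end{proof}

\subsection{The Hamiltonian structure}

We restrict \eqref{Ham} to $\Gamma_q$. We use the variables $(\theta,I)$ on $\mathbb F$ and $\zeta=(b,z)$ elsewhere, where $b$ is supported in $\Lambda$ and $z$ outside $\Lambda$. Hamiltonians are expanded in monomials
\[
e^{\ii\ell\cdot\theta}\zeta_{n_1}^{\sigma_1}\cdots\zeta_{n_d}^{\sigma_d},\qquad
\sum\sigma_in_i+(\pi(\ell),0)=0,\qquad\sum\sigma_i+\sum\ell_j=0,
\]
with $\zeta^+=\zeta$ and $\zeta^-=\bar\zeta$. The coefficients are analytic in a complex ball around $I^\flat$ of radius comparable to $q^{-5\delta}$. For $P$ homogeneous of degree $d$ in $\zeta$ put
\[
\nb P=\sum_\ell e^{\rho|\ell|}(\rho q^\delta)^{\sum_{j\in\mathcal S}|\ell_j|}\sup_{I,n,\sigma}|P_{\ell,n,\sigma}(I)| ,
\]
where $\rho>0$ is small. Let $\nb P_0$ be the same sum without the factor containing $q$. Write
\[
H=\mathcal N+\sum_{d\ge2}P_d,\qquad \mathcal N=h(I)+\sum\lambda(n)|\zeta_n|^2 .
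\]
The amplitudes on $\mathcal S$ are $O(q^{-\delta})$. Hence (B1), (B3) and Cauchy's estimates in $\ell^1$ give $\nb{P_d}\le C^d$. Apart from terms depending only on the actions of the modes on the axis, every monomial has at least two factors off the axis.

We use the usual consequences of momentum conservation and Young's inequality.
\begin{itemize}
\item The Poisson bracket in $\zeta$ of terms of degrees $d,d'$ has norm $\lesssim dd'\nb P\nb{P'}$. The bracket in $(\theta,I)$ has degree $d+d'$ and costs an extra factor $q^{5\delta}$, after shrinking $\rho$ and the ball by a constant factor. So Lie series converge in the norm $\sum_d(cq^{-5\delta})^{d-2}\nb{P_d}$ when the generating function is small in that norm.
\item For a term of degree $d$, the $\zeta$ component of the vector field is $\lesssim C^d\nb P_0\|\zeta\|_{\ell^1}^{d-2}\|\zeta\|_a$ in $H^a$. Also $|\partial_\theta P|\lesssim C^d\nb P_0\|\zeta\|_{\ell^1}^{d-2}\|\zeta\|_{\ell^2}^2$. The multilinear versions hold too.
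\end{itemize}
Up to higher degree, the bracket with $\mathcal N$ multiplies a monomial by $\pm\ii$ times its \emph{divisor} $D+\ell\cdot\Omega(I)$, where $D=\sum\sigma_i\lambda(n_i)$. To \emph{remove} a set of monomials means to apply the time-one flow of the Hamiltonian obtained by dividing them by these factors. Conjugate monomials are always removed together.

\begin{proposition}\label{prop:nf}
There is an analytic symplectic change of variables, defined for $\|\zeta\|_{\ell^1}\le q^{-10\delta}$, with the following properties. It fixes the functions of $x$ alone and moves $(\theta,I)$ by $O(q^{10\delta}\|\zeta\|_{\ell^1}^2)$. It and its inverse at most double $\|\zeta\|_{s_0}$ and $\|\zeta\|_s$. It transforms $H$ into
\[
h(I)+\sum_{n\in\Lambda}\tilde\lambda_n(I)|b_n|^2+\sum\lambda(n)|z_n|^2+\mathcal M+\mathcal A+\mathcal D+\mathcal R ,
\]
where $\tilde\lambda_n=\lambda(n)+O(q^{-0.9})$ and, in the norm $\nb\cdot_0$:
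\begin{itemize}
\item[(i)] $\mathcal M=\sum_{\ft=(k,l;n)}C_\ft(I)e^{-\ii\ell_\ft\cdot\theta}b_kb_l\bar b_n+\mathrm{c.c.}$, with $|C_\ft|=(\gamma_\ft+o(1))g$ for real $I$.
\item[(ii)] $\mathcal A$ is $O(1)$ and consists of monomials $z_k\bar z_l$ and $b_n^\pm z_k\bar z_l$. In the former, either $k=l$, or $k_2=l_2$ and $|k_1|,|l_1|\le2q^{0.9}$.
\item[(iii)] $\mathcal D$ is $O(g)$ and consists of monomials $\bar b_nz_kz_l$ and their conjugates, where $n$ is not a root.
\item[(iv)] The quadratic part of $\mathcal R$ is $O(q^{-s-2})$. Its cubic terms are $O(1)$ if they have no factor $b$, $O(q^{-0.85})$ if they have two, and $O(g^2)$ if they have one or three. Its part of degree $d\ge4$ is at most $(Cq^{5\delta})^{d-2}$.
\end{itemize}
\end{proposition}
\begin{proof}
After shrinking $\rho$, the terms with $|\ell|>(\log q)^2$ are smaller than any power of $q$. We leave them in $\mathcal R$. We call any other monomial \emph{far} if $|D|\ge q^{0.9}$; its divisor is then $\gtrsim q^{0.9}$.

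\emph{Step 1: far quadratic terms.} Remove the far quadratic monomials. Since $\nb{P_2}\lesssim1$, the new quadratic terms are smaller than the removed ones by a factor $O(q^{-0.9})$. After a number of repetitions depending only on $s$, the far quadratic part is $O(q^{-s-2})$. All other quadratic and cubic terms have changed by $O(q^{-0.9})$.

The monomials $\zeta_k\zeta_l$ off the axis are far, since $D\gtrsim q^2$. A monomial $\zeta_k\bar\zeta_l$ has $k_2=l_2$ and $D=k_1^2-l_1^2$. It is far unless it is as in (ii). In \eqref{Ham} the diagonal terms off the axis vanish, because $|U|^2-\int|U|^2$ has mean zero. So they are now $O(q^{-0.9})$. At the roots the diagonal term is $\chi_{n_1}(I)|b_n|^2$, and $\chi_{n_1}=O(q^{-1})$ by Lemma \ref{lem:high}.

\emph{Step 2: the frequencies on $\Lambda$.} Consider $e^{\ii\ell\cdot\theta}|b_n|^2$ with $\ell\ne0$. If $\ell\notin\mathcal L$, the divisor is $\gtrsim q^{-4\delta}$ by Lemma \ref{lem:excl}. If $\ell=\sum c_\ft\ell_\ft$ with $|c|\le r$, it is $\gtrsim1$ by \eqref{tune} and (P3). If $|c|>r$, the weight in $\nb\cdot$ shows that these terms are $O(q^{-s-2})$ in $\nb\cdot_0$.

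Remove the terms of the first two kinds. The generating function is $O(q^{-0.9+4\delta})$. Its bracket in $\zeta$ with the quadratic terms not already in $\mathcal R$ vanishes. This defines $\tilde\lambda_n$. The cubic part still equals the original $P_3$ up to $O(q^{-0.85})$.

\emph{Step 3: cubic terms.} We keep the monomials with no factor $b$, and put those of the form $b^\pm z\bar z$ in $\mathcal A$. The other far monomials of $P_3$ are removed. They include those with three equal signs.

Up to conjugation, the remaining monomials are $e^{\ii\ell\cdot\theta}\zeta_k\zeta_l\bar\zeta_n$ with $n\in\Lambda$, by Lemma \ref{lem:class}(a). If $n\in\{k,l\}$, the third factor is on the axis. The coefficient in $P_3$ is then zero, again because $|U|^2-\int|U|^2$ has mean zero. Otherwise Lemma \ref{lem:class} applies. So $(k,l;n)$ is a triangle or $k,l\notin\Lambda$, and $k,l$ are off the axis with $|k_1|,|l_1|\gtrsim q$. The harmonic $\ell$ has charge $-1$. There are three cases.
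\begin{itemize}
\item If $\ell\notin\mathcal L$, we remove the monomial, using Lemma \ref{lem:excl}.
\item If $\ell=\sum c_\ft\ell_\ft$ with $|c|\ge2$, the terms are $O(g^2)$ in $\nb\cdot_0$ and go to $\mathcal R$.
\item If $\ell=-\ell_\ft$, the term is $O(g)$, and its divisor is $-2\langle k,l\rangle_\omega+2\de a_\ft+o(1)$. If $(k,l;n)=\ft$, it goes to $\mathcal M$. If $(k,l;n)$ is another triangle, or if $k,l\notin\Lambda$ and $n$ is a root, the divisor is $\gtrsim1$ by (P3) or Lemma \ref{lem:acc}, and we remove the term. Otherwise it goes to $\mathcal D$.
\end{itemize}
The new cubic terms are the brackets of the generating function with the quadratic perturbation. For the far monomials they are $O(q^{-0.9})$. For the others the generating function is $O(q^{4\delta})$, but by Step 1 the quadratic perturbation is $O(q^{-0.9})$ on all their factors. So all new cubic terms are $O(q^{-0.85})$.

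By \eqref{Ham}, the coefficient of $b_kb_l\bar b_n$ for a triangle is twice the conjugate of the mean of $U$ in $x$. When $n$ is a root this holds up to $O(q^{-1})$, by Lemma \ref{lem:high}. Thus $C_\ft=2\overline{U_{\ell_\ft}}+O(q^{-0.85})$, and (i) follows from \eqref{tune}.

The quadratic generating functions are $O(q^{-0.85})$, the cubic one is $O(q^{4\delta})$, and all their monomials have at least two factors off the axis. This gives the bounds in degree $d\ge4$ and the properties of the change of variables.
\end{proof}

By Proposition \ref{prop:bg}(iv) and Cauchy's estimate, there is a real $I^\sharp=I^\flat+O(q^{-0.9})$ at which every triangle $\ft=(k,l;n)$ is exactly resonant:
\begin{equation}\label{exact}
\tilde\lambda_k+\tilde\lambda_l-\tilde\lambda_n=\ell_\ft\cdot\Omega .
\end{equation}
We define $I'$ to be $I^\sharp$ on $\mathbb F$, $(\eps\beta^*_n)^2$ at each root $n$, and zero elsewhere. Since $\eps q\to0$, $I'$ is small for large $q$.

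\section{Approximation argument}\label{sec:app}

We work in the coordinates of Proposition \ref{prop:nf} and in the slow time $\tau=\eps gt$. Put
\[
R=q^{1+3\delta},\qquad \vartheta(j,k)=\max\{1,|j|/R,|k|/R\},\qquad \|z\|_{(a)}=\|\vartheta^az\|_{\ell^2}.
\]
The bounds on vector fields also hold in these norms. Since $s_0>1$ and $q\mid k$ on $\Gamma_q$,
\begin{equation}\label{norms}
\|z\|_{\ell^1}\lesssim q^{1/2+3\delta}\|z\|_{(s_0)},\qquad \|z\|_{(a)}\lesssim\|z\|_a\lesssim R^a\|z\|_{(a)} .
\end{equation}
We measure $\theta$, $I-I^\sharp$, $b$ and $z$ in the respective \emph{units}
\[
1,\qquad \eps q^{-1},\qquad \eps,\qquad \eps_z=\eps q^{-3/4},
\]
using $\|\cdot\|_{(s_0)}$ for $z$.

\begin{lemma}\label{lem:rem}
Consider a complex domain on which $\theta$ lies in a fixed narrow strip and the other variables are bounded in their units. There the vector field differs from that of
\[
\dot\theta=-\Omega(I^\sharp),\quad \dot I=0,\quad
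\ii\dot b=\tilde\lambda(I^\sharp)b+\partial_{\bar b}\mathcal M(\theta,I^\sharp,b),\quad
\ii\dot z=\lambda z+\partial_{\bar z}(\mathcal A+\mathcal D)
\]
by $O(q^{-\delta})$, in these units and in slow time. In the norm $\|\cdot\|_{(s)}$, the error in $z$ is $O(q^{-\delta})(1+\|z\|_{(s)}/\eps_z)$.
\end{lemma}
\begin{proof}
By \eqref{norms}, $\|z\|_{\ell^1}\lesssim\eps q^{-1/4+3\delta}$. The table lists the largest contributions, in the units and divided by $\eps$.
\begin{center}
\begin{tabular}{ll|ll}
replacing $I$ by $I^\sharp$ & $q^{-1}$ & quadratic part of $\mathcal R$ & $q^{-s-5/4}/\eps$\\
derivatives in $I$, in $\dot\theta$ & $\eps q^{5\delta}$ & terms $bbz$ of $\mathcal R$, in $\dot z$ & $q^{-0.1}$\\
quadratic part of $\mathcal A$, in $\dot I$ & $q^{-1/2}$ & terms $zzz$ of $\mathcal R$, in $\dot z$ & $q^{-1/4+3\delta}$\\
cubic terms, in $\dot I$ & $\eps q$ & terms $bbb$, $bzz$ of $\mathcal R$ & $g^2$\\
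terms $bzz$, in $\dot b$ & $q^{-3/2}$ & degree at least four & $\eps q^{3/4+10\delta}$
\end{tabular}
\end{center}
Since $\eps\lesssim q^{-s}$, $s-1\ge200\delta$ and $\delta\le1/800$, each entry is $O(q^{-3\delta})=O(gq^{-\delta})$. The last assertion holds because the bounds on vector fields are linear in the high norm.
\end{proof}

Let $w'$ be confined by $(I',q,\eta')$ on $[0,T]$, with coordinates $(\theta',I'(t),b',z')$. In this section primes refer to $w'$. The change of variables fixes the functions of $x$ alone and is tame. Hence
\[
|I'(t)-I^\sharp|+\big||b'|-\eps\beta^*\big|+\|z'\|_{s_0}\le C_q\eta',\qquad \|z'\|_s\le C_q\eta'e^{\eta't}.
\]
We take $\eta'\le\eps g/10$ so small that all the terms $C_q\eta'$ below are at most $q^{-\delta}$. We write $\kappa$ for quantities which tend to $0$ as $q\to\infty$, uniformly in $T$ and $w'$.

Define phases $\phi_n(t)$ as follows. At the roots $\phi_n=\arg b_n'$, and at the $\sm_i$, $\phi_n=-\tilde\lambda_n(I^\sharp)t$. The relations
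\[
\phi_k+\phi_l-\phi_n-\ell_\ft\cdot\theta'+\arg C_\ft(I^\sharp)=\pi/2,\qquad\ft=(k,l;n),
\]
then determine the phases at $\sn_{N-1},\dots,\sn_0$ and at the $\sk_i$. By Lemma \ref{lem:rem} and \eqref{exact}, $\dot\phi_n+\tilde\lambda_n(I^\sharp)=O(\kappa\eps g)$ for all $n\in\Lambda$.

For a second solution $w$ put
\[
X_n=\eps^{-1}e^{-\ii\phi_n}(b_n-b'_n),\qquad
Z=|\theta-\theta'|+\frac{|I-I'(t)|}{\eps q^{-1}}+\frac{\|z-z'\|_{(s_0)}}{\eps_z},\qquad Z_s=\frac{\|z-z'\|_{(s)}}{\eps_z}.
\]
Let $f(X)=\mathcal F(\beta^*+X)$ and $X^0=\beta^0-\beta^*$.

\begin{lemma}\label{lem:ineq}
As long as $|X|\le1+\sup|X^0|$ and $Z\le1$, we have, in the sense of Dini derivatives,
\begin{align}
\Big|\frac{dX}{d\tau}-f(X)\Big|+\Big|\frac{dZ}{d\tau}\Big|&\le\kappa(|X|+Z)+C|X|Z,\label{low}\\
\Big|\frac{dZ_s}{d\tau}\Big|&\le(\kappa+C|X|)Z_s+\kappa(|X|+Z)e^{\tau/10}.\label{high}
\end{align}
\end{lemma}
\begin{proof}
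By Cauchy's estimate, the errors in Lemma \ref{lem:rem} have Lipschitz constant $O(q^{-\delta})$. For the high norm, apply the same estimate on a domain with $\|z\|_{(s)}\lesssim\eps_z+\|z(\tau)\|_{(s)}+\|z'(\tau)\|_{(s)}$. This contributes $\kappa Z_s+\kappa(|X|+Z)e^{\tau/10}$.

When $\theta=\theta'$, the choice of the phases turns the field of $\mathcal M$ into \eqref{toy}, with couplings $\gamma_\ft+o(1)$. Each of its terms contains a factor off the axis, which is $O(|X|+\kappa)$. So replacing $\theta'$ by $\theta$ costs $C(|X|+\kappa)Z$.

The terms $\mathcal A$ and $\mathcal D$ define operators on $z$ which depend on $(\theta,I,b)$. Write the difference of the two equations as the operators of $w$ applied to $z-z'$, plus a term of size $C_q(|X|+Z)\|z'\|_{(a)}$, where $a\in\{s_0,s\}$. By the choice of $\eta'$, this last term is admissible. The operator of $\mathcal D$ has norm $\lesssim\eps g(|X|+\kappa)$, by Proposition \ref{prop:nf}(iii).

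The operator of $\lambda+\mathcal A$ is self-adjoint in $\ell^2$, so only its commutator with $\vartheta^a$ affects the norms. The quadratic part commutes with $\vartheta$, by Proposition \ref{prop:nf}(ii). The cubic part has size $O(\eps)$ and shifts frequencies by $O(q+|\ell|)$. Its commutator is therefore of relative size $O(\eps q/R)=O(q^{-\delta}\eps g)$.
\end{proof}

\begin{proposition}[Approximation argument]\label{prop:app}
There is $\tau_1$ such that the following holds. For every $\epsilon_1>0$, all large $q$ and all $T\ge\tau_1/(\eps g)$, there is a solution $w\in C([0,T];H^s)$, supported in $\Gamma_q$, with
\[
|X-X^0|+Z\le\epsilon_1e^{-\tau/2},\qquad Z_s\lesssim1 .
\]
\end{proposition}
\begin{proof}
We use Wa\.zewski's retraction argument. Let $\Pi$ be the orthogonal projection onto the negative eigenspaces of $Df(0)$. Put
\[
Y=\Pi(X-X^0),\qquad V=|(1-\Pi)(X-X^0)|+Z .
\]
By \eqref{low} and Lemma \ref{lem:toy}, we can fix $\tau_1\geq1$ with the following property. For small $\epsilon_2>0$ and $\tau\ge\tau_1-1$, as long as $|Y|,V\le2\epsilon_2e^{-\tau/2}$,
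\[
-\frac{dV}{d\tau}\le\frac{|Y|+V}{100}+\kappa e^{-\tau/2},\qquad
-\frac{d|Y|}{d\tau}\ge|Y|-\frac{|Y|+V}{100}-\kappa e^{-\tau/2}.
\]
Take $q$ so large that $\kappa\ll\epsilon_2$. At the final time $\bar\tau=\eps gT$ prescribe $V=0$ and any $Y$ with $|Y|\le\epsilon_2e^{-\bar\tau/2}$. This determines a point of $H^s$, from which we solve the equation backwards.

As long as $|Y|\le\epsilon_2e^{-\tau/2}$, the first inequality gives $V\le\frac1{10}\epsilon_2e^{-\tau/2}$. The second then shows that $e^{\tau/2}|Y|$ strictly increases backwards in time whenever it equals $\epsilon_2$. Suppose that every solution reached this value at some time in $[\tau_1,\bar\tau]$. The exit time would be continuous, and the exit direction $Y/|Y|$ would give a retraction of a ball onto its boundary. Hence some solution satisfies $|Y|,V\le\epsilon_2e^{-\tau/2}$ on $[\tau_1,\bar\tau]$.

On $[0,\tau_1]$, Gronwall's lemma and \eqref{low} give $|X-X^0|+Z\le C(\tau_1)(\epsilon_2+\kappa)$. For small $\epsilon_2$ this is the first bound. It keeps the solution in the domain of the coordinates and bounded in $\ell^1$, so $H^s$ regularity persists. Finally $|X|+Z\lesssim e^{-\tau/2}$ and $Z_s(\bar\tau)=0$. Integrating \eqref{high} backwards gives $Z_s\lesssim1$.
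\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

\paragraph{Proof of Proposition \ref{prop:step}.}
We have $\sqrt{I'_{h_*}}=Gh_*^{-s}$, so the condition at $h_*$ holds for small $\eta'$. Let $w$ be given by Proposition \ref{prop:app}. The coordinate changes are Lipschitz in $H^{s_0}$, so
\[
\|w(t)-w'(t)\|_{s_0}\le C_qe^{-\eps gt/2}.
\]
It remains to check that $w$ is confined by $(I^0,q_0,\eta)$. It is supported in $\Gamma_q\subset\Gamma_{q_0}$. Its actions on the fixed set $\mathbb F$ are $I^*+o(1)$. By Proposition \ref{prop:bg}(i), they contribute at most $\eta/2$ to both norms. The other modes contribute at most $2\|\zeta\|_{s_0}$ and $2\|\zeta\|_s$. By \eqref{norms},
\[
\|\zeta\|_{s_0}\lesssim R^{s_0}\eps\lesssim q^{s_0(1+3\delta)-s}\to0,\qquad
\|z-z'\|_s\lesssim R^s\eps_z\lesssim q^{3\delta s-3/4}\to0 .
\]
Also $\|z'\|_s\le\frac\eta{20}e^{\eta t}$ for small $\eta'$.

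By \eqref{cost}, if $\epsilon_1$ is small, then $\|b\|_s\le\eta/10$ on an interval $0\le\tau\le\tau_*$ which does not depend on $q$. For $\tau\ge\tau_*$ we have $\|b\|_s\lesssim1$, while $e^{\eta t}\ge e^{\eta\tau_*/(\eps g)}\to\infty$. Thus $2\|\zeta\|_s\le\frac\eta2e^{\eta t}$ on $[0,T]$ for large $q$. \qed

\paragraph{Proof of Theorem \ref{thm:main}.}
We may assume that $\mu$ is small. Start from the state $\Sigma_0=(0,1,\mu/2)$. Apply Proposition \ref{prop:step} repeatedly, with $G=k$ at the $k$-th step. This gives states $\Sigma_k=(I^k,q_k,\eta_k)$, sites $h_k$ and constants $C_k,c_k,T_k$.

Fix $n$ and let $T=\max\{n,T_1,\dots,T_n\}$. A one-dimensional solution $w^{n,n}$ with actions $I^n$ is confined by $\Sigma_n$. Descending through the steps, we obtain solutions $w^{n,k}$ confined by $\Sigma_k$ on $[0,T]$, with
\[
\|w^{n,0}(t)-w^{n,k}(t)\|_{s_0}\le\sum_{i\le k}C_ie^{-c_it}.
\]
Hence there are times $t_k$, independent of $n$, such that
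\begin{equation}\label{persist}
h_k^s\,|w^{n,0}_{(h_k,0)}(t)|\ge k/4\qquad\text{for }k\le n,\quad t_k\le t\le n .
\end{equation}
Moreover $\|w^{n,0}(0)\|_s\le\mu/2$, and $\|w^{n,0}(t)\|_{s_0}\le\mu/2$ on $[0,n]$.

By (B1), the corresponding data $u^n(0)$ have $H^s$ norm at most $\mu$. A subsequence converges weakly in $H^s$ and strongly in $H^{s_0}$. Since $H^{s_0}$ is an algebra and the solutions are uniformly bounded in it, they converge in $H^{s_0}$ on compact time intervals to a global solution $u$. We have $\|u(0)\|_s\le\mu$, and $u$ stays in $H^s$ by persistence of regularity. The bound \eqref{persist} passes to the limit. By (B1), $\|u(t)\|_s\ge k/8$ for all $t\ge t_k$. \qed

\paragraph{Proof of Corollary \ref{cor}.}
By scaling, every rectangular two-torus reduces to some $\T^2_\omega$. If $\omega=a/b$ is rational and $v$ solves the equation on the square torus, then $av(a^2t,ax,ay)$ solves it on $\T^2_\omega$. So this case follows from Theorem \ref{thm:chen}. In higher dimension, take solutions which depend on two variables only. For the last statement, approximate the initial datum in $H^s$ by trigonometric polynomials and use continuous dependence on a finite time interval. \qed

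\end{document}
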